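\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Om}{\Omega}
\newcommand{\GC}{\Gamma_C}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Finite Energy Solutions in Elastodynamic Contact:\\ Existence and Nonuniqueness for the Dynamic Signorini Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

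\begin{document}
\maketitle

\begin{abstract}
\noindent We study a linearly elastic body which moves in frictionless unilateral contact with a rigid obstacle. The material has no viscosity, and the Signorini condition is imposed on the displacement. In dimension $d\ge2$ the existence of weak solutions for this model is a long-standing open problem. We prove that every admissible datum of finite energy gives rise to infinitely many weak solutions, on any time interval, all continuous in the energy space. After a nondegenerate impact, such as that of a ball on a wall, infinitely many of them conserve energy exactly.
\par
The proof has two components. (1) A change of state variable and a hidden $H^{-1/2}$ trace estimate for the adjoint problem yield, by duality, a nonnegative pressure which keeps the body outside the obstacle. This resembles the method used by Chueshov, Lasiecka and Webster for supersonic flow-plate interactions. (2) The pressure is then concentrated on thin strips which travel faster than Rayleigh waves. Such loads draw the surface towards the obstacle, and an iteration produces the complementarity condition.
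\smallskip\par
\noindent{\bf Key terms:} dynamic contact, Signorini problem, elastodynamics, hidden regularity, Rayleigh speed, convex integration.
\smallskip\par
\noindent{\bf MSC 2020:} 35L86, 74M15, 74M20, 74H20, 74H25
\end{abstract}

\section{Introduction}
\subsection{Physical Motivation}
The impact of an elastic body on a rigid support is a basic problem of contact mechanics. Its standard model combines linear elastodynamics with three requirements at the surface: the body does not enter the obstacle, the obstacle can only push, and it pushes only where the two touch. The static problem is a convex minimization and is well understood. The dynamic problem goes back at least to Duvaut and Lions \cite{DL} and is solved numerically as a matter of routine. Yet for a purely elastic body in two or three dimensions it has not been known whether a solution exists, even for smooth data; see the discussions in \cite{CHR,EJK}.

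This paper proves existence for all data of finite energy. It also shows that uniqueness fails, and that conservation of energy does not restore it.

\subsection{Notation}
The norm and inner product of $H=L_2(\Om;\R^d)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Duality pairings are written $\dual{\cdot}{\cdot}$, and a prime on a function of time is its time derivative. We set $y_\pm=\max(\pm y,0)$, and $X\lesssim Y$ means $X\le CY$. Near a smooth part of $\pd\Om$ we use coordinates $(x',r)$, where $r$ is the distance to the boundary and $x'$ is the nearest boundary point. The outer normal is $n$.

\subsection{PDE Description of the Model}
\begin{assumption}\label{as}{\rm
$\Om\subset\R^d$, $d\ge2$, is a bounded Lipschitz domain. The clamped part $\Gamma_D\subset\pd\Om$ is closed and may be empty. The potential contact part $\GC\subset\pd\Om\setminus\Gamma_D$ is a nonempty compact $(d-1)$-dimensional submanifold with smooth, possibly empty, boundary, and $\pd\Om$ is $C^\infty$ near $\GC$. The density is $1$ and the stress is
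\[
\sigma(u)=(c_p^2-2c_s^2)({\rm div}\,u)\,{\rm Id}+c_s^2(\nabla u+\nabla u^T),\qquad c_p^2\ge2c_s^2>0 .
\]}
\end{assumption}
Let $g\in H^{1/2}(\GC)$ be the gap between the undeformed body and the obstacle. We write
\[
\ga u=-u\cdot n|_{\GC},\qquad w[u]=g+\ga u ,
\]
so that $w[u]$ is the current gap. With $\la$ the contact pressure, the problem is
\begin{equation}\label{sig}
\begin{cases}
u''-{\rm div}\,\sigma(u)=f&\text{in }\Om\times(0,T),\\
u(0)=u_0,\quad u'(0)=u_1,\\
u=0\ \text{ on }\Gamma_D,\qquad \sigma(u)n=0&\text{on }\pd\Om\setminus(\Gamma_D\cup\GC),\\
\sigma(u)n=-\la n,\quad w[u]\ge0,\quad\la\ge0,\quad\la\,w[u]=0&\text{on }\GC .
\end{cases}
\end{equation}

\subsubsection{Parameters and New Challenges}
We include no viscosity and no surface compliance, and we do not replace the gap by the normal velocity. Each of these changes supplies compactness or monotonicity which \eqref{sig} lacks. The other relevant parameter is the Rayleigh speed of surface waves. It is smaller than $c_s$. A load can therefore travel faster than surface waves without radiating into the body, and in this range the surface compliance is negative. The scalar wave equation has no such range.

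\subsection{Energies and State Space}
Let $V=\{v\in H^1(\Om;\R^d):v|_{\Gamma_D}=0\}$ and $a(u,v)=\int_\Om\sigma(u):\nabla v$. By Korn's inequality, $\|v\|_V^2=a(v,v)+\|v\|^2$ defines an equivalent norm. The state space is $V\times H$. The energy and the space of finite energy trajectories are
\[
E[u](t)=\tfrac12\big(\|u'(t)\|^2+a(u(t),u(t))\big),\qquad
\bX=C([0,T];V)\cap C^1([0,T];H),
\]
with $\|u\|_\bX=\max_t(\|u\|_V+\|u'\|)$. Formally,
\[
E[u](t)=E[u](0)+\int_0^t(f,u')+\int_0^t\dual{\la}{\ga u'} .
\]
The last term is not defined on $\bX$. The integral of $\dual{\la}{w[u]}$ is defined, but its principal part is the indefinite form $\int(a(u,u)-\|u'\|^2)$. For this reason the condition $\la w=0$ may be lost under weak limits.

\subsection{Definitions of Solutions}
Data $(u_0,u_1,f)\in V\times H\times L_1(0,T;H)$ are \emph{admissible} if $w[u_0]\ge0$. We put $E_0=\frac12(\|u_1\|^2+a(u_0,u_0))$.

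\smallskip\noindent{\bf Weak Solutions.} A function $u\in\bX$ is a weak solution of \eqref{sig} if $u(0)=u_0$, $u'(0)=u_1$, $w[u]\ge0$, and
\begin{equation}\label{VI}
(u',v-u)\Big|_0^T+\int_0^T\big[a(u,v-u)-(u',v'-u')-(f,v-u)\big]dt\ge0
\end{equation}
for every $v\in L_2(0,T;V)\cap H^1(0,T;H)$ with $w[v]\ge0$.

\smallskip
This is the usual variational inequality. Ordinarily one asks only for bounded energy, while we require continuity in $V\times H$. Weak solutions on adjacent time intervals can be concatenated.

\subsection{Description of Past Results}
Obstacle problems in one space dimension have been treated since the work of Amerio and Prouse \cite{AP} and Schatzman \cite{Sch}. In higher dimensions the closest results concern the \emph{scalar} wave equation. Lebeau and Schatzman \cite{LS} proved existence, uniqueness and conservation of energy in a half-space, using positivity of the Dirichlet-to-Neumann operator. Kim \cite{Kim} proved existence in bounded domains by compensated compactness. Neither argument covers the Lam\'e system. For that system existence is known for viscoelastic materials \cite{AS,EJK,PS} and for modified contact laws \cite{EJK}. To our knowledge there is no earlier general existence theorem for \eqref{sig} with $d\ge2$.

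A similar difficulty arises in the paper of Chueshov, Lasiecka and Webster \cite{CLW} on plates in supersonic flow. There, too, the natural quadratic form is indefinite and the energy relation contains an undefined trace. These authors pass to a new state variable with positive energy and prove a hidden $H^{-1/2}$ estimate for the offending trace. Duality turns this estimate into finite energy bounds for a boundary input, and a fixed point argument concludes. Sections \ref{s:hid} and \ref{s:dual} have a similar structure, with inputs constrained to a cone. Their trace lemma does not apply to the Lam\'e system, and ours has a different proof.

The second half of the argument draws on three sources. The reversed response of a half-space to loads moving faster than Rayleigh waves is classical \cite{CH}, as are the anomalies it causes in special contact problems \cite{CD,GB}. That exponentially thin sets can carry a finite force is the capacity effect of Cioranescu and Murat \cite{CM}. The passage from subsolutions to solutions with prescribed energy is modeled on the work of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2} on the Euler equations. Our two theorems have counterparts in that theory \cite{W,Sz}.

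\subsection{Statement of Main Results}
Assumption \ref{as} is in force throughout, and $T>0$ is arbitrary.

\begin{theorem}[{\bf Existence}]\label{th1}
For all admissible data, problem \eqref{sig} has infinitely many weak solutions. More precisely, there is $e_0\in C[0,T]$ with $e_0(0)=E_0$ and
\[
e_0\le C\big(\|u_0\|_V+\|u_1\|+\|f\|_{L_1(0,T;H)}\big)^2
\]
with the following property. Every $e\in C[0,T]$ with $e(0)=E_0$ and $e>e_0$ on $(0,T]$ is the energy of infinitely many weak solutions. The constant $C$ does not depend on the data or on $g$.
\end{theorem}

By concatenation, solutions exist for all $t\ge0$. For the next result define $A:V\to V'$ by $\dual{Au}{v}=a(u,v)$. The \emph{free motion} $u^0$ solves $(u^0)''+Au^0=0$ with data $(u_0,u_1)$, and we put $w^0=w[u^0]$.

\begin{theorem}[{\bf Energy}]\label{th2}
Let the data be admissible, with $f=0$, $Au_0\in H$ and $u_1\in V$.
\begin{enumerate}
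\item[(a)] If $w^0\ge0$ on some interval $[0,t_1]$, $t_1>0$, then Theorem \ref{th1} holds with $e_0\equiv E_0$.
\item[(b)] Suppose that $w^0\ge0$ on $[0,t_*]$, where $0\le t_*<T$, and that $w^0$ is $C^\infty$ on $[t_*,t_*+s_0]\times\GC$ for some $s_0>0$. Suppose that $w^0(t_*)$ vanishes at exactly one point $x_*$, which is interior to $\GC$ and is a nondegenerate minimum, and that $\pd_tw^0(t_*,x_*)<0$. Then infinitely many weak solutions satisfy $E[u](t)=E_0$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

Part (b) includes the Hertz impact of an unstrained ball on a flat wall. In that case $\Gamma_D=\emptyset$, $\GC$ is a cap facing the wall, and $u^0=tu_1$ with $u_1$ a constant vector normal to the wall.

\begin{remark}
For general data we do not obtain the inequality $E[u]\le E_0$. Part (a) obtains it up to an arbitrarily small excess, and part (b) obtains equality. We make no claim about a local energy balance, and we propose no rule for selecting a physical solution. Theorem \ref{th:relax} below shows that the set of weak solutions is not weakly closed, even under a uniform energy bound. This accounts for the difficulty met by compactness methods.
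\end{remark}

\subsection{Proof Strategy}
\begin{enumerate}
\item We drop the condition $\la w=0$ and call the resulting motions subsolutions. Their \emph{defect} is $D(t)=\dual{\la(t)}{w(t)}\ge0$.
\item We construct a subsolution whose defect is bounded at each time, by treating $\la\ge0$ as a boundary control. The time primitive of the adjoint state has a monotone boundary force. Monotonicity gives a hidden trace bound, and duality gives the control. The same result removes the force errors made in later steps.
\item A fast travelling load lowers $D$ and raises $E$ in a fixed ratio $K$. A slow one raises both. Alternating them, we obtain a sequence which converges strongly in $\bX$ to a solution with any prescribed energy above $E+KD$.
\item For Theorem \ref{th2} we show that a subsolution can be continued with small defect, and that a nondegenerate impact admits a subsolution with $E+KD<E_0$.
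\end{enumerate}

\section{Abstract Setup}
\subsection{Operators and Spaces}
Let $W=H^{1/2}(\GC)$. The map $\ga:V\to W$ has a bounded right inverse $\cR$, so $\ga^*$ embeds $W'$ isomorphically in $V'$. Let $W_+$ be the cone of nonnegative functions and $W'_+$ its dual cone. Smooth strictly positive functions are dense in $W_+$, by extension and mollification. They are dense in $W'_+$ by the bipolar theorem.

For $0<t\le T$ we use on $W'$ the norms
\[
|\la|_t=\sup\big\{\dual{\la}{\ga v}:\ \|v\|_V+t^{-1}\|v\|\le1\big\}.
\]
With constants independent of $t$ and $t'$,
\begin{gather}
|\la|_t\le (t/t')|\la|_{t'}\quad(t'\le t),\qquad |\la|_t\lesssim\|\la\|_{W'}\lesssim t^{-1/2}|\la|_t,\label{n1}\\
0\le\la\le\bar\la\ \Longrightarrow\ |\la|_t\lesssim|\bar\la|_t .\label{n2}
\end{gather}
For the last bound in \eqref{n1}, cut $v$ off to a boundary strip of width $t$, on which its $L_2$ norm is at most $Ct^{1/2}\|v\|_V$. For \eqref{n2}, use $\dual{\la}{\ga v}\le\dual{\bar\la}{|\ga v|}$ and $|\ga v|=\ga(-|v\cdot\bar n|\bar n)$, where $\bar n$ is a smooth extension of $n|_{\GC}$. If $z\in\bX$ and $z(0)=0$, then
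\begin{equation}\label{n3}
|\dual{\la}{\ga z(t)}|\le2|\la|_t\max_{[0,t]}(\|z\|_V+\|z'\|).
\end{equation}

Fix $\rho\in C_0^\infty(\frac12,1)$ with $\rho\ge0$ and $\int\rho=1$. Let $J_\tau$ be convolution in time with $\rho_\tau=\tau^{-1}\rho(\cdot/\tau)$. It uses only past values and preserves positivity.

\subsection{Subsolutions and Forces in an Extended Space}
A \emph{subsolution} is a function $u\in\bX$ with the given initial data and $w[u]\ge0$, such that
\[
u''+Au=f+\ga^*\la\quad\text{for some }\la=\la[u]\in C((0,T];W'_+),
\]
and such that $D[u](t)=\dual{\la(t)}{w[u](t)}$ tends to $0$ as $t\to0$. We set $D[u](0)=0$.

For a subsolution, the left side of \eqref{VI}, taken over $[\delta,T]$, equals $\int_\delta^T(\dual{\la}{w[v]}-D[u])$. Letting $\delta\to0$, we see that the left side of \eqref{VI} is at least $-\int_0^TD[u]$. This proves the following.

\begin{lemma}\label{l:lim}
If subsolutions $u_j$ converge in $\bX$ and $D[u_j]\to0$ uniformly, then the limit is a weak solution.
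\end{lemma}

For $t_0\ge0$, let $\cF_{t_0}$ be the space of pairs $F=(F^1,F^2)\in L_1(0,T;H)\times W^{1,1}(0,T;V')$ which vanish on $[0,t_0]$. In particular $F^2(0)=0$. We extend $F$ by zero to $t<0$, let it act as the force $F^1+F^2$, and put
\[
\|F\|_\cF=\|F^1\|_{L_1(0,T;H)}+\|(F^2)'\|_{L_1(0,T;V')}.
\]
The operator $J_\tau$ is a contraction from $\cF_{t_0}$ to $\cF_{t_0+\tau/2}$, and $J_\tau F\to F$ as $\tau\to0$. By the standard energy estimate, the solution of $z''+Az=F$ with zero data satisfies $\|z\|_\bX\lesssim\|F\|_\cF$. Hence a force which is smooth in time with values in $V'$, and vanishes in the past, produces a solution which is smooth in time with values in $V$.

\section{Proof of Main Results}
\subsection{Hidden Regularity of a Monotone Pressure}\label{s:hid}
Finite energy controls only time averages of the boundary force. Monotonicity improves this to a bound at each time.

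\begin{lemma}[{\bf Trace Regularity}]\label{l:hid}
Let $0\le t'<t\le T$. Let $\psi\in C^\infty([t',t];V)$ solve $\psi''+A\psi=P+Q+\ga^*M$, where $P,Q,M$ are continuous with values in $V'$, $H$, $W'_+$, and $M$ is nonincreasing. Then
\[
|M(t)|_t\lesssim\frac{t}{t-t'}\Big(\max_{[t',t]}\big(\|\psi\|_V+\|\psi'\|+\|P\|_{V'}\big)+\int_{t'}^t\|Q\|\Big).
\]
\end{lemma}
\begin{proof}
Take $0\le\chi\in C_0^\infty(t',t)$ with $\int\chi=1$ and $\sup\chi+\int|\chi'|\lesssim(t-t')^{-1}$. Then $0\le M(t)\le\bar M:=\int\chi M$, and
\[
\dual{\bar M}{\ga v}=\int\big[-\chi'(\psi',v)+\chi\,a(\psi,v)-\chi\dual{P+Q}{v}\big].
\]
This gives the stated bound for $|\bar M|_t$. Now apply \eqref{n2}.
\end{proof}

\subsection{Duality and Construction of a Subsolution}\label{s:dual}
\begin{lemma}\label{l:dual}
There is a constant $L$ with the following property. Let $t_a>0$, $0<\tau\le4t_a$, $w_0\in W_+$, $F\in\cF_{2t_a}$ and $R=\|F\|_\cF$. Let $\Lambda$ be the set of $\la\in L_2(0,T;W')$ which vanish for $t<t_a$ and satisfy
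\[
\la(t)\ge0,\qquad|\la(t)|_t\le LR,\qquad\dual{\la(t)}{w_0}\le L^2R^2\qquad\text{for a.e. }t.
\]
Let $z_\la$ solve $z''+Az=J_\tau(F+\ga^*\la)$ with zero data. Then for some $\la\in\Lambda$,
\[
\|z_\la\|_V\le LR,\qquad\|z_\la'\|\le LR,\qquad w_0+\ga z_\la\ge0\qquad\text{on }[0,T].
\]
\end{lemma}
\begin{proof}
We may assume $R>0$. Suppose that there is no such $\la$.

\smallskip\noindent{\bf Step 1: Separation.} The set $\Lambda$ is convex and weakly compact. So is its image in $L_2(0,T;V\times H\times L_2(\GC))$ under the continuous affine map $\la\mapsto(z_\la,z_\la',w_0+\ga z_\la)$. The three required inequalities define a closed convex set disjoint from this image. Strict separation gives $(p,q,\mu)\in L_2(0,T;V'\times H\times L_2(\GC))$, necessarily with $\mu\ge0$, such that
\[
\int_0^T\big[\dual{p}{z_\la}+(q,z_\la')+\dual{\mu}{w_0+\ga z_\la}\big]<-LRN\quad(\la\in\Lambda),\qquad N=\int_0^T(\|p\|_{V'}+\|q\|).
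\]
Extend $p,q,\mu$ by zero and put $J^*h(t)=\int\rho_\tau(s)h(t+s)ds$. Let $y\in C^\infty(\R;V)$ solve
\[
y''+Ay=J^*p-(J^*q)'+\ga^*J^*\mu,\qquad y=0\ \text{ for }t\ge T .
\]
Convolution commutes with the equation. Integration by parts, first for smooth $p,q,\mu$ of compact support and then by density, turns the inequality into
\begin{equation}\label{sep}
\int_0^T\dual{\la}{\ga y}+m_0+LRN<-\int_0^T\dual{F}{y}\quad(\la\in\Lambda),\qquad m_0=\int_0^T\dual{\mu}{w_0}\ge0 .
\end{equation}

\noindent{\bf Step 2: Change of variable.} Put $\psi(t)=\int_t^Ty$, $P(t)=\int_t^TJ^*p$ and $M(t)=\int_t^TJ^*\mu$. Then
\[
\psi''+A\psi=P+J^*q+\ga^*M .
\]
Here $M\ge0$ is nonincreasing, $\dual{M(t)}{w_0}\le m_0$, and $\|P\|_{V'}\le N$. Define
\[
\mathsf e(t)=\max_{[t,T]}(\|\psi\|_V+\|y\|),\qquad\omega(t)=1-t_a/t,\qquad S=\sup_{t_a<t\le T}\omega(t)\mathsf e(t)<\infty .
\]
Since $\int\dual{F}{y}=\int(F^1,y)+\int\dual{(F^2)'}{\psi}$, the right side of \eqref{sep} is at most $R\,\mathsf e(2t_a)\le2RS$. Taking $\la=0$ gives
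\begin{equation}\label{sep0}
S>0,\qquad m_0\le2RS,\qquad N\le2S/L .
\end{equation}
Apply Lemma \ref{l:hid} with $t'=(t+t_a)/2$. Then $t/(t-t')=2/\omega(t)$ and $\omega(t')\ge\omega(t)/2$. For $L\ge2$ we obtain
\begin{equation}\label{Mb}
|M(t)|_t\le C_1S\,\omega(t)^{-2}\qquad(t_a<t\le T),
\end{equation}
where $C_1\ge1$ does not depend on $L$.

\smallskip\noindent{\bf Step 3: The boundary term.} Let $t_a<t\le s\le T$. Since $\omega$ is increasing and $\omega\le1$, \eqref{sep0} and \eqref{Mb} show that
\[
\la=\frac{LR\,\omega(t)^2}{C_1S}\,M\,{\bf 1}_{[s,T]}
\]
belongs to $\Lambda$. Inserting it in \eqref{sep} gives $\omega(t)^2\int_s^T\dual{M}{\ga y}\le2C_1S^2/L$. The energy identity for $\psi$ is
\[
E[\psi](s)=\dual{P(s)}{\psi(s)}+\int_s^T\big[(J^*q,y)-\dual{J^*p}{\psi}+\dual{M}{\ga y}\big].
\]
Thus $\omega(t)^2E[\psi](s)\lesssim NS+S^2/L\lesssim S^2/L$. Also $\mathsf e(t)^2\lesssim\max_{[t,T]}E[\psi]$, because $\psi(T)=0$. Hence $S^2\le CS^2/L$, where $C$ depends only on $T$ and the body. This is impossible for $L>C$.
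\end{proof}

\begin{proposition}[{\bf Correction by a Pressure}]\label{p:cor}
Let $t_0\ge0$, $F\in\cF_{t_0}$, $\|F\|_\cF\le R$ and $w_0\in W_+$. There are $z\in\bX$ with zero data and $\la\in C((0,T];W'_+)$, both vanishing for $t\le t_0/2$, such that
\begin{gather*}
z''+Az=F+\ga^*\la,\qquad w_0+\ga z\ge0,\\
\|z\|_\bX+|\la(t)|_t\le CR,\qquad\dual{\la(t)}{w_0}\le CR^2,
\end{gather*}
and $|\la(t)|_t+\dual{\la(t)}{w_0}\to0$ as $t\to0$. If also $F',F''\in\cF_{t_0}$ and $\delta^2\|F''\|_\cF\le R$ for some $\delta>0$, then we can require in addition that $\|z'\|_\bX\le CR/\delta$. The constant $C$ is independent of $t_0$, $w_0$ and $\delta$.
\end{proposition}
\begin{proof}
Put $F_0=F$ and $F_{j+1}=F_j-J_{\tau_j}^3F_j$, with $\tau_j$ so small that $\|F_j\|_\cF\lesssim8^{-j}R$. Apply Lemma \ref{l:dual} to $J_{\tau_j}F_j$, with $\tau=\tau_j$, $t_a=t_0/2+\tau_j/4$, and $2^{-j-1}w_0$ in place of $w_0$. Then apply $J_{\tau_j}$ once more. We obtain $z_j$ and $\la_j\ge0$, smooth in time and vanishing for $t\le t_a$, with
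\[
z_j''+Az_j=J_{\tau_j}^3F_j+\ga^*\la_j,\qquad2^{-j-1}w_0+\ga z_j\ge0,
\]
and, by \eqref{n1},
\[
\|z_j\|_\bX+\tau_j\|z_j'\|_\bX+|\la_j(t)|_t\lesssim8^{-j}R,\qquad\dual{\la_j(t)}{w_0}\lesssim2^j8^{-2j}R^2 .
\]
The sums $z=\sum z_j$ and $\la=\sum\la_j$ have the stated properties. The limit at $t=0$ follows from uniform convergence, since each term vanishes near $0$.

Under the additional hypothesis we may take $\tau_j=4^{-j}\delta$. Indeed, the operators $1-J_\tau^3$ commute, have norm at most $2$, and satisfy $\|(1-J_\tau^3)G\|_\cF\le3\tau\|G'\|_\cF$. So $\|F_j\|_\cF\lesssim2^j\tau_{j-1}\tau_{j-2}\|F''\|_\cF\lesssim8^{-j}R$ for $j\ge2$. Then $\sum\|z_j'\|_\bX\lesssim R/\delta$.
\end{proof}

\begin{proposition}\label{p:sub}
For all admissible data there is a subsolution with $E[u]+D[u]\le CR^2$, where $R=\|u_0\|_V+\|u_1\|+\|f\|_{L_1(0,T;H)}$.
\end{proposition}
\begin{proof}
If $R=0$, take $u=0$. Otherwise write $u_1=\sum v_j$ and $Au_0=\sum h_j$, where $v_j\in C_0^\infty(\Om)$, $h_j\in H$, and $\sum(\|v_j\|+\|h_j\|_{V'})\lesssim R$. Let $\chi_j(t)=\chi(t/\delta_j)$, where $\chi\in C_0^\infty(-1,1)$ equals $1$ near $0$. Choose $\delta_j\le1$ with $\delta_j(\|v_j\|_V+\|Av_j\|+\|h_j\|)\le2^{-j}R$.

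The function $z^0=\sum t\chi_jv_j$ has data $(0,u_1)$, and satisfies $\ga z^0=0$ and $\|z^0\|_\bX\lesssim R$. The force $F=f-Au_0-(z^0)''-Az^0$ has the components
\[
F^1=f-\sum\big[(t\chi_j)''v_j+t\chi_jAv_j+\chi_jh_j\big],\qquad F^2=-\sum(1-\chi_j)h_j .
\]
Hence $F\in\cF_0$ and $\|F\|_\cF\lesssim R$. Apply Proposition \ref{p:cor} with $w_0=w[u_0]$, and put $u=u_0+z^0+z$. Then $D[u]=\dual{\la}{w_0}+\dual{\la}{\ga z}$. By \eqref{n3} this is at most $CR^2$ and tends to $0$ as $t\to0$.
\end{proof}

\subsection{Travelling Loads}
\subsubsection{The Boundary Multiplier}
Consider the half-space $r>0$ under the pressure $e^{i(x_1-Ut)}$, where $x_1$ is a tangential coordinate and $0<U<c_s$. Put
\[
a_p=(1-U^2/c_p^2)^{1/2},\qquad a_s=(1-U^2/c_s^2)^{1/2},\qquad\mathsf R(U)=4a_pa_s-(1+a_s^2)^2 .
\]
The decaying solutions of the form $Z(r)e^{i(x_1-Ut)}$ have
\[
(Z_1,Z_r)=b_p(i,-a_p)e^{-a_pr}+b_s(a_s,i)e^{-a_sr},
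\]
and their other $d-2$ components are multiples of $e^{-a_sr}$. At $r=0$, with the exponential factor omitted,
\[
\sigma_{1r}=-c_s^2\big[2ia_pb_p+(1+a_s^2)b_s\big],\qquad\sigma_{rr}=c_s^2\big[(1+a_s^2)b_p-2ia_sb_s\big],
\]
and $\sigma_{jr}=-c_s^2a_sZ_j$ for the other components. So if $\mathsf R(U)\neq0$, every traction is attained by exactly one decaying solution. Let $Z$ be the one with $\sigma_{rr}=-1$ and no shear. Then $b_p=(1+a_s^2)/(c_s^2\mathsf R)$ and $b_s=-2ia_p/(c_s^2\mathsf R)$, so that
\begin{equation}\label{m}
m(U):=Z_r(0)=\frac{a_p(1-a_s^2)}{c_s^2\,\mathsf R(U)} .
\end{equation}
We also set
\[
k(U)=\int_0^\infty\Big(U^2|Z|^2+\sigma(Ze^{ix_1}):\nabla\overline{Ze^{ix_1}}\Big)dr>0 .
\]
As $U\to0$ we have $\mathsf R=2U^2(c_s^{-2}-c_p^{-2})+O(U^4)$, while $\mathsf R\to-1$ as $U\to c_s$. Hence we can fix a slow speed $U_1$ with $m(U_1)>0$ and a fast speed $U_2$ with $m(U_2)<0$. Define
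\[
K=\frac{k(U_2)}{2|m(U_2)|}.
\]
By Green's formula, $m(U_2)<0$ means that the static form in the moving frame, $a(u,u)-U^2\|\pd_1u\|^2$, has lost positivity. This is the analogue of the supersonic regime of \cite{CLW}.

\subsubsection{Concentrated Loads}
Let $\Gamma_1$ be a finite union of coordinate patches with disjoint closures in the interior of $\GC$. We require that on each patch the first coordinate $\varphi$ satisfy $|\nabla_\Gamma\varphi|=1$, as it does in Fermi coordinates. The measure of $\GC\setminus\Gamma_1$ can be made arbitrarily small. Put $\theta=\varphi(x')-Ut$.

\begin{lemma}\label{l:load}
Let $U\in\{U_1,U_2\}$, $m=m(U)$ and $k=k(U)$. Let $0<t_1<T$ and $\ep>0$. Let $\al\ge0$ be smooth with compact support in $(t_1,T]\times\Gamma_1$, and let $\ell\ge0$ be continuous on $[t_1,T]\times\GC$. There are $p_N\in\bX$ and smooth $\la_N$, vanishing for $t\le t_1$, with $p_N''+Ap_N=\ga^*\la_N$, such that the following hold uniformly in $t$ as $N\to\infty$.
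\begin{enumerate}
\item[(a)] $\la_N\ge-\al$, and $\ga p_N\ge-2m_-\al\ell-o(1)$ uniformly on $\GC$.
\item[(b)] $\|p_N\|\to0$, and $(p_N,p_N',\la_N)$ is bounded and tends weakly to $0$ in $V\times H\times W'$.
\item[(c)] $E[p_N]\to kI_0$ and $\dual{\la_N}{\ga p_N}\to2mI_0$, where $\big|I_0(t)-\int_{\GC}\al^2\ell\big|\le\ep$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a finite smooth partition of unity $\{\chi_i\}$ on $[t_1,T]\times\GC$, and let $\ell_i$ be the minimum of $\ell$ on ${\rm supp}\,\chi_i$. Then $\sum\chi_i\ell_i\le\ell$. If the partition is fine enough, then
\[
I_0=\int_{\GC}\al^2\sum_{i,j}\chi_i\chi_j\min(\ell_i,\ell_j)
\]
is within $\ep$ of $\int\al^2\ell$. For $\nu\in\mathbb Z\setminus\{0\}$ put
\[
q_i=1-e^{-N\ell_i},\qquad\al_\nu=\al\sum_i\chi_iq_i^{|\nu|},\qquad h_\nu=\frac1{N|\nu|},\qquad\la_N=\sum_{\nu\ne0}\al_\nu e^{i\nu N\theta}.
\]
The Poisson kernel $\sum_{\nu\in\mathbb Z}q_i^{|\nu|}e^{i\nu\vartheta}$ is positive, so $\la_N\ge-\al$. With $q=\max q_i$ we have, uniformly in $N$,
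\begin{equation}\label{amp}
\|\al_\nu\|_{C^l}\le C_lq^{|\nu|},\qquad\sum_\nu h_\nu q^{|\nu|}=2\max\ell_i,\qquad\sum_\nu h_\nu^2\lesssim N^{-2}.
\end{equation}
For $\nu>0$ let $z_\nu+\zeta_\nu$ be the solution given by Lemma \ref{l:wkb} of the Appendix, with amplitude $\al_\nu$ and $h=h_\nu$. For $\nu<0$ take complex conjugates. Put $p_N=\sum(z_\nu+\zeta_\nu)$. The sum of the $\zeta_\nu$ is $O(N^{-2})$ in $\bX$, and its trace is uniformly $O(N^{-2})$.

\smallskip\noindent{\bf Proof of (a).} By \eqref{wkb} and \eqref{m},
\[
\ga p_N=m\sum_\nu h_\nu\al_\nu e^{i\nu N\theta}+O(N^{-2})=\frac{2m\al}{N}\sum_j\chi_j\log\frac1{|1-q_je^{iN\theta}|}+O(N^{-2}).
\]
The logarithm lies between $-\log2$ and $N\ell_j$. This gives (a).

\smallskip\noindent{\bf Proof of (c).} Expand $E[\sum z_\nu]$ and $\dual{\la_N}{\ga\sum z_\nu}$ as Hermitian double sums over $\nu,\nu'$. Each first derivative of $z_\nu$ is $e^{i\nu N\theta}$ times a function which, with its $x'$-derivatives, is $O(q^{|\nu|}(1+r/h_\nu)^{-2})$. For $\nu\ne\nu'$, two integrations by parts in $\varphi$ bound the corresponding term by
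\[
C\,(N|\nu-\nu'|)^{-2}\big(h_\nu q^{|\nu|}+h_{\nu'}q^{|\nu'|}\big).
\]
By \eqref{amp} these terms add up to $O(N^{-2})$. The diagonal terms of the two sums are, respectively, $\frac12kh_\nu\int\al_\nu^2+O(h_\nu^2)$ and $mh_\nu\int\al_\nu^2+O(h_\nu^2)$. Moreover,
\[
\sum_{\nu\ne0}h_\nu\int_{\GC}\al_\nu^2=\frac2N\int_{\GC}\al^2\sum_{i,j}\chi_i\chi_j\log\frac1{1-q_iq_j}=2I_0+O(N^{-1}),
\]
because $1-q_iq_j$ lies between $e^{-N\min(\ell_i,\ell_j)}$ and twice that number. This gives (c), since the bound on $\la_N$ proved next makes the $\zeta_\nu$ negligible.

\smallskip\noindent{\bf Proof of (b).} In a patch, the Fourier transform of $\al_\nu e^{i\nu N\varphi}$ is $O(q^{|\nu|}(1+|\xi-\nu Ne_1|)^{-d-1})$. By the Cauchy--Schwarz inequality,
\[
|\widehat{\la_N}(\xi)|^2\lesssim\sum_\nu q^{2|\nu|}(1+|\xi-\nu Ne_1|)^{-d-1}.
\]
Hence $\|\la_N\|_{W'}^2\lesssim\sum h_\nu q^{2|\nu|}\lesssim1$. The pairing of $\la_N$ with a smooth function is $O(\sum h_\nu^2)$, and so is the pairing of $p_N'$ with an element of $C_0^\infty(\Om)$. Finally $\|p_N\|\lesssim\sum h_\nu^{3/2}\to0$. Together with the energy bound, this proves (b).
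\end{proof}

\subsection{Iteration and Completion of the Proof of Theorem \ref{th1}}
Lemma \ref{l:load} requires smooth lower bounds for the gap and the pressure. Proposition \ref{p:cor} provides them.

\begin{lemma}[{\bf Approximation}]\label{l:app}
Let $u$ be a subsolution, $0<t_1<T$ and $\ep>0$. There is a subsolution $\tilde u$, equal to $u$ on $[0,t_1/4]$, with $\|\tilde u-u\|_\bX+|D[\tilde u]-D[u]|\le\ep$. Moreover, there are smooth $\tilde w,\tilde\la>0$ on $[t_1,T]\times\GC$ such that, for $t\ge t_1$,
\[
w[\tilde u]\ge\tilde w,\qquad\la[\tilde u]\ge\tilde\la,\qquad\Big|\int_{\GC}\tilde\la\tilde w-D[u]\Big|\le\ep .
\]
\end{lemma}
\begin{proof}
Write $w=w[u]$ and $\la=\la[u]$. Let $\chi(t)$ be smooth, with values in $[0,1]$, equal to $0$ for $t\le t_1/2$ and to $1$ for $t\ge t_1$. The function $u+\chi(J_\tau u-u)$ solves the equation with pressure $\la+\chi(J_\tau\la-\la)$, up to the force
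\[
\chi(J_\tau f-f)+2\chi'(J_\tau u-u)'+\chi''(J_\tau u-u).
\]
As $\tau\to0$, this force tends to $0$ in $L_1(0,T;H)$. The changes in $u$ and $\la$ tend to $0$ in $\bX$ and in $C([0,T];W')$. Fix a small $\tau$.

On $[t_1/4,T]$, approximate $w$ and $\la$ uniformly in $W$ and $W'$ by smooth positive functions, using a partition of unity in time. Applying $J_\tau$ gives smooth $\tilde w,\tilde\la>0$ which are arbitrarily close to $J_\tau w$ and $J_\tau\la$ in $C^2([t_1/2,T];W)$ and $C^2([t_1/2,T];W')$. Add $\chi\cR(\tilde w-J_\tau w)$ to the displacement and $\chi(\tilde\la-J_\tau\la)$ to the pressure. The gap is now $(1-\chi)w+\chi\tilde w$, the pressure is $(1-\chi)\la+\chi\tilde\la$, and the total force error is arbitrarily small in $\cF_{t_1/2}$.

Cancel this error by Proposition \ref{p:cor} with $w_0=0$. This can only increase the gap and the pressure. The correction vanishes on $[0,t_1/4]$, so by \eqref{n1} it is small in $\bX\times C([0,T];W')$.
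\end{proof}

\begin{lemma}\label{l:step}
Let $u$ be a subsolution, and let $U,m,k$ be as in Lemma \ref{l:load}. Let $0\le I\in C[0,T]$ vanish on $[0,2t_1]$, where $0<2t_1<T$, and suppose that $D[u]+2mI\ge0$. For every $\ep>0$ there is a subsolution $\hat u$, equal to $u$ on $[0,t_1/4]$, such that on $[0,T]$
\[
|E[\hat u]-E[u]-kI|+|D[\hat u]-D[u]-2mI|+|E[\hat u-u]-kI|+\|\hat u-u\|\le\ep .
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:app} with a small $\ep'$. Choose $\Gamma_1$ and $\zeta\in C_0^\infty(\Gamma_1;[0,1])$ such that $\tilde D=\int\zeta^2\tilde\la\tilde w$ is positive and at least $D[u]-2\ep'$ on $[t_1,T]$. Let $\chi(t)$ be a smooth cutoff, equal to $0$ near $[0,t_1]$ and to $1$ on $[2t_1,T]$. Put
\[
\al=\chi\zeta\tilde\la,\qquad\ell=\frac{\vartheta(t)\,\tilde w}{2|m|\tilde\la},\qquad
\vartheta=\begin{cases}2mI/\tilde D,&m>0,\\ \min(2|m|I/\tilde D,\,1-\ep'),&m<0.\end{cases}
\]
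If $m>0$, then $\int\al^2\ell=I$. If $m<0$, then $2|m|I\le D[u]$, so $\int\al^2\ell=I+O(\ep')$. In both cases $2m_-\al\ell\le(1-\ep')\tilde w$.

Apply Lemma \ref{l:load} with $\ep'$. By part (a), $\hat u=\tilde u+p_N$ is a subsolution for large $N$. The trajectory of $(\tilde u,\tilde u',\la[\tilde u])$ over $[t_1,T]$ is compact in $V\times H\times W'$. By part (b), the cross terms between $\tilde u$ and $p_N$ in $E$ and $D$ therefore tend to $0$ uniformly. Part (c) completes the proof.
\end{proof}

\begin{theorem}[{\bf Relaxation}]\label{th:relax}
Let $u$ be a subsolution. Let $e\in C[0,T]$ satisfy $e(0)=E_0$ and
\begin{equation}\label{strict}
\Delta[u]:=e-E[u]-KD[u]>0\qquad\text{on }(0,T].
\end{equation}
Then $u$ is a limit in $C([0,T];H)$ of weak solutions with the same data and with energy $e$. There are infinitely many such solutions.
\end{theorem}
\begin{proof}
Fix $\eta>0$, and put $u^{(0)}=u$ and $\ep_j=4^{-j}$. Given a subsolution $u^{(j)}$ satisfying \eqref{strict}, we apply Lemma \ref{l:step} twice.

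First take $U=U_1$ and define $I$ by $(k+2Km)I=(\Delta[u^{(j)}]-\ep_j)_+$. This vanishes near $0$. The resulting $\hat u$ has $\Delta[\hat u]=\min(\Delta[u^{(j)}],\ep_j)$ up to an error. The error is arbitrarily small and is supported in a fixed compact subset of $(0,T]$. So we can arrange that $0<\Delta[\hat u]\le2\ep_j$ on $(0,T]$.

Next take $U=U_2$ and define $I$ by $2|m|I=(D[\hat u]-\ep_j)_+$. Now $k+2Km=0$, so $\Delta$ changes only by an error of the same kind. We obtain $u^{(j+1)}$ with $0<\Delta[u^{(j+1)}]\le3\ep_j$ on $(0,T]$ and $D[u^{(j+1)}]\le2\ep_j$. In particular,
\[
0\le e-E[u^{(j+1)}]\le(3+2K)\ep_j .
\]
In each application, the energy of the increment equals the gain in energy, up to an arbitrarily small error. The energy never exceeds $e$. With sufficiently small errors we therefore have
\[
\|u^{(j+1)}-u^{(j)}\|\le2^{-j-1}\eta,\qquad E[u^{(j+1)}-u^{(j)}]\lesssim\max_t(e-E[u^{(j)}])+\ep_j\lesssim4^{-j}.
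\]
Thus $u^{(j)}$ converges in $\bX$. By Lemma \ref{l:lim} the limit is a weak solution. It has energy $e$ and lies within $\eta$ of $u$ in $C([0,T];H)$.

Finally, $u$ is not itself one of these solutions, since $E[u]\neq e$. So they cannot form a finite set.
\end{proof}

Theorem \ref{th1} follows with $e_0=E[u]+KD[u]$, where $u$ is given by Proposition \ref{p:sub}.

\begin{remark}
Subsolutions with $D\not\equiv0$ exist, by Lemma \ref{l:step} with $U=U_1$. They violate \eqref{VI} for $v=-\cR g$. Yet by Theorem \ref{th:relax} they are weak limits of solutions with bounded energy.
\end{remark}

\subsection{Energy Balance and Completion of the Proof of Theorem \ref{th2}}
From now on $f=0$.

\subsubsection{Continuation with Small Defect}
We continue a subsolution by penalization, and restart whenever averaging has cost a fixed amount of energy. Discarding an energy defect by restarting is a device familiar from compressible flow \cite{BFH}.

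\begin{lemma}\label{l:cont}
Let $0<t_-<t_+\le t_1<T$, and let $u$ be a subsolution on $[0,t_1]$. Suppose that $(u,u')$ is H\"older continuous of order $5/8$ in $V\times H$ on $[t_-,t_+]$. Suppose that $E[u]<E_1$ and $D[u]<\eta$ on $[t_-,t_1]$, where $E_1,\eta$ are constants. Then there is a subsolution on $[0,T]$, equal to $u$ on $[0,t_-]$, with $E<E_1$ and $D<\eta$ on $[t_-,T]$.
\end{lemma}
\begin{proof}
We find $\delta=\delta(E_1,\eta)>0$ and a subsolution on a longer interval $[0,t_2]$ with the following properties. It equals $u$ on $[0,t_-]$ and satisfies the hypotheses with a smaller $t_+$. Moreover, either $t_2=T$, or its energy at $t_2$ is at most $E[u](t_1)-\delta$. Since energy is nonnegative, finitely many repetitions then reach $T$.

\smallskip\noindent{\bf Step 1: Penalization.} Continue $u$ to $[t_1,T]$ by a solution of
\[
u_\ep''+Au_\ep=\ga^*\la_\ep,\qquad\la_\ep=\ep^{-1}w[u_\ep]_- .
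\]
Galerkin's method and the compactness of $\ga:V\to L_2(\GC)$ give a weakly continuous solution with
\[
E[u_\ep]+(2\ep)^{-1}\|w[u_\ep]_-\|^2_{L_2(\GC)}\le E[u](t_1).
\]
Set $u_\ep=u$ and $\la_\ep=\la[u]$ for $t\le t_1$. Note that $D_\ep=\dual{\la_\ep}{w[u_\ep]}\le0$ for $t>t_1$. Along a subsequence, $u_\ep\to\hat u$ in $C([0,T];H)$, with weak convergence of the state at each time. The limit is weakly continuous and satisfies $w[\hat u]\ge0$. Both $E[u_\ep]$ and $E[\hat u]$ are at most $\bar E(t):=E[u](\min(t,t_1))$. It follows that $(\hat u,\hat u')$ is strongly continuous at $t_1$.

\smallskip\noindent{\bf Step 2: Averaging.} Let $t_0=(t_-+t_+)/2$ and $\tau<t_0-t_-$. Put $v_\ep=J_\tau u_\ep$ and $v=J_\tau\hat u$. Fix $t\ge t_0$ and test the equation for $u_\ep$ with $\phi(s)=\rho_\tau(t-s)(v_\ep(t)-u_\ep(s))$. Since $\int\phi'=0$,
\[
\dual{J_\tau\la_\ep}{w[v_\ep]}(t)-J_\tau D_\ep(t)=\int a(u_\ep,\phi)\,ds-\int\big(u_\ep'(s)-v_\ep'(t),\phi'(s)\big)ds .
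\]
The first integral is nonpositive by Jensen's inequality. For the second we use
\[
\|\phi'(s)\|\lesssim E_1^{1/2}(\tau|\rho_\tau'|+\rho_\tau)(t-s),\qquad
\int\rho_\tau(t-s)\|u_\ep'(s)-v_\ep'(t)\|^2ds\le2\big(J_\tau\bar E-E[v_\ep]\big)(t),
\]
together with $(\rho')^2\lesssim\rho$ and the Cauchy--Schwarz inequality. Next,
\[
\dual{J_\tau\la_\ep}{w[v_\ep]}=(v_\ep'',v_\ep+\cR g)+a(v_\ep,v_\ep+\cR g).
\]
This expression and $E[v_\ep]$ are lower semicontinuous as $\ep\to0$. Thus $v$ solves the equation on $[t_0,T]$ with nonnegative gap and pressure, $E[v]\le J_\tau\bar E$, and
\begin{equation}\label{Dv}
D[v]\le J_\tau\big({\bf 1}_{[0,t_1]}D[u]\big)+C_2E_1^{1/2}\big(J_\tau\bar E-E[v]\big)^{1/2},
\end{equation}
where $C_2$ depends only on $\rho$. Since $\|v''\|\lesssim\tau^{-1}$, the equation gives $|\la[v]|_\tau\lesssim1$. By \eqref{n1},
\begin{equation}\label{lav}
\|\la[v]\|_{W'}\lesssim\tau^{-1/2}.
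\end{equation}
Define $\delta$ by $C_2(2E_1\delta)^{1/2}=\eta/2$. On $[t_0,t_1+\tau]$ the last term of \eqref{Dv} is uniformly $o(1)$ as $\tau\to0$, by strong continuity. Let $t_2$ be the first time after $t_1+\tau$ at which $E[v]=E[u](t_1)-2\delta$, and let $t_2=T$ if there is none. On $[t_1+\tau,t_2]$ we have $D[v]\le\eta/2$. Hence $E[v]<E_1$ and $D[v]<\eta$ on $[t_0,t_2]$, with margins independent of small $\tau$.

\smallskip\noindent{\bf Step 3: Gluing.} Let $\chi(t)$ rise smoothly from $0$ to $1$ on $[t_0,t_+]$. The function $(1-\chi)u+\chi v$ has nonnegative gap and pressure. By H\"older continuity, its force error is $O(\tau^{5/8})$ in $L_1(0,T;H)$. Cancel the error by Proposition \ref{p:cor}, with $w_0=0$ and with the origin of time at $t_-$. The correction vanishes up to time $(t_-+t_0)/2$, and it is $O(\tau^{5/8})$ in $\bX\times C([0,T];W')$. By \eqref{lav} it changes $D$ by $O(\tau^{1/8})$. On $[t_0,t_+]$ the state and pressure of $v$ converge uniformly to those of $u$. For small $\tau$ we have the required subsolution.
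\end{proof}

\noindent{\it Proof of Theorem \ref{th2}(a).} We may assume $t_1<T$. The free motion is a subsolution on $[0,t_1]$ with $D=0$, $E=E_0$ and $(u^0)'\in\bX$. Given $e$, take $t_-=t_1/2$ and $\eta>0$ with $(1+K)\eta\le\min_{[t_-,T]}(e-E_0)$. Lemma \ref{l:cont} with $E_1=E_0+\eta$ gives a subsolution satisfying \eqref{strict}. Apply Theorem \ref{th:relax}.\qed

\subsubsection{The First Impact}
To leave room for the travelling loads, we apply the pressure slightly before each point reaches the obstacle. This removes energy.

\begin{lemma}\label{l:imp}
Under the hypotheses of Theorem \ref{th2}(b), put $s=t-t_*$. On some interval $0\le s\le s_1$ there is a subsolution which starts from the state of $u^0$ at $t_*$, is H\"older continuous of order $5/8$ in $V\times H$, and satisfies $E+KD<E_0$ for $0<s\le s_1$.
\end{lemma}
\begin{proof}
Center normal coordinates $x'$ on $\GC$ at $x_*$. Put $w_*=w^0|_{s=0}$, $v=-\pd_sw^0(0,0)>0$ and $\beta=(d+1)/4$. Near $0$ we have $w_*=Q(x')+O(|x'|^3)$ with $Q$ a positive definite quadratic form, and $w_*>0$ elsewhere. Let $\kappa\in(0,\frac12)$ be a small constant, to be fixed in Step 3. In Steps 1 and 2 the constants may depend on $\kappa$, and $s$ ranges over a short fixed interval.

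\smallskip\noindent{\bf Step 1: An approximate solution.} Let $B_1$ be the convolution of $y_-$ with an even mollifier which is positive exactly on $(-1,1)$. Put $B(y)=\kappa B_1(y/\kappa)$. Then $B$ is convex, $B\ge y_-$, and $B=y_-$ for $|y|\ge\kappa$. Also $0\le B-yB'\le\kappa$, because the derivative of $B-yB'$ is $-yB''$. For $s>0$ define
\[
y=\frac{w^0-\kappa^2w_*}{s},\qquad b(s,x')=sB(y),
\]
and let $b=0$ for $s\le0$. Then
\begin{equation}\label{b}
w^0+b=s\,(y+B(y))+\kappa^2w_*\ge\kappa^2w_*,\qquad b_s=B-yB'+B'\,\pd_sw^0\ge0 .
\end{equation}
The function $b$ is supported in $|x'|^2\lesssim s$, and $|\pd_s^i\pd_{x'}^\al b|\lesssim s^{1-i-|\al|/2}$. With $\xi=s-r/c_p$, put
\[
\Psi=-c_p\int_0^\xi b(s',x')\,ds',\qquad z^1=\nabla\Psi,\qquad\la^1=c_pb_s\ge0 .
\]
Then $\ga z^1=b$. The field $z^1$ is Lipschitz, is supported in $|x'|^2\lesssim\xi$, and is smooth away from the ray $\{\xi=0,\ x'=0\}$. Its second derivatives are $O(\xi^{-1})$. Since $\int_0^1\min(1,\tau/\xi)^2\xi^{(d-1)/2}d\xi\lesssim\tau^{5/4}$, its state is H\"older continuous of order $5/8$.

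The part of $\pd_s^2-c_p^2\Delta$ given by $\pd_s^2-c_p^2\pd_r^2$ annihilates $\Psi$. Also $\sigma(z^1)n=-\la^1n+O(s^{1/2})$ on the boundary. Therefore $(z^1)''+Az^1=\ga^*\la^1-F^1-F^2$, where the body force $F^1=-\nabla(\Psi_{ss}-c_p^2\Delta\Psi)$ and the surface force $F^2$ satisfy
\[
|\pd_s^iF^1|\lesssim\xi^{-i},\qquad|\pd_s^iF^2|\lesssim s^{1/2-i},
\]
and both are supported in $|x'|^2\lesssim\xi$.

\smallskip\noindent{\bf Step 2: Correction.} Split $F=(F^1,F^2)$ by smooth dyadic partitions into pieces $F_{jl}$ with $\xi\sim2^{-j}$ and $s\sim2^{-l}$. Here $j\ge l-2$, and the surface force occurs only for $|j-l|\le2$. We have $F_{jl}\in\cF_{2^{-l-1}}$ and
\[
\|F_{jl}\|_\cF+4^{-j}\|F_{jl}''\|_\cF\lesssim R_{jl}:=2^{-l/8-j\beta}.
\]
For the body force this holds because its spatial support has volume $O(2^{-2j\beta})$. For the surface force we use the trace embedding of $V$ in $L_p$ with $1/p=1/2-1/(4(d-1))$. It shows that a bounded surface force on $|x'|^2\lesssim s$ has $V'$ norm $O(s^{(d-1)/4+1/8})$.

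Apply Proposition \ref{p:cor} to $F_{jl}$, with $\delta=2^{-j}$ and $w_0=c\,\kappa^22^{-(j+l)/16}w_*$. The constant $c>0$ is chosen so that these functions add up to at most $\kappa^2w_*$. Let $z^2$ and $\la^2$ be the sums of the corrections. At time $s$ only the terms with $2^{-l}\le4s$ contribute. Hence
\begin{equation}\label{z2}
\|z^2(s)\|_V+\|(z^2)'(s)\|+|\la^2(s)|_s\lesssim s^{\beta+1/8},\qquad\dual{\la^2(s)}{w_*}\lesssim s^{2\beta+1/8}.
\end{equation}
The state of $z^2$ is H\"older continuous of order $5/8$, since $\beta\ge3/4$ gives $\sum2^{5j/8}R_{jl}<\infty$. By \eqref{b}, the function $u=u^0+z^1+z^2$ has $w[u]\ge0$. It solves the equation with pressure $\la^1+\la^2\ge0$.

Let $\zeta_s=\zeta(x'/\sqrt s)$, where $\zeta\ge0$ is a bump function equal to $1$ on the unit ball. Then $s\lesssim w_*+s\zeta_s$ on $\GC$. The function $s\zeta_s$ has a lift $\phi$, supported in $r\le s$, with $\|\phi\|_V+s^{-1}\|\phi\|\lesssim s^\beta$. So \eqref{z2} gives
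\begin{equation}\label{mass}
s\dual{\la^2(s)}{1}\lesssim s^{2\beta+1/8}.
\end{equation}

\noindent{\bf Step 3: Energy and defect.} The cross term in the energy between $u^0$ and $z^1+z^2$ has time derivative $\dual{\la^1+\la^2}{\pd_sw^0}$. The energy density of $z^1$ is $b_s(\xi,x')^2+O(\xi^{1/2})$. By \eqref{z2} and \eqref{mass}, as $s\to0$,
\[
E[u](s)-E_0=c_p\int_0^s\!\!\int_{\GC}b_s\,(b_s+\pd_sw^0)+o(s^{2\beta}).
\]
Similarly,
\[
D[u](s)=c_p\int_{\GC}b_s\,(w^0+b)+o(s^{2\beta}).
\]
Here the terms containing $\la^2$ are estimated by \eqref{n3}, \eqref{z2}, \eqref{mass} and $w^0+b\le w_*+Cs$. For $\dual{\la^1}{\ga z^2}$ we use $\|\la^1\|_{L_2(\GC)}\lesssim s^{\beta-1/2}$ and $\|\ga z^2\|^2_{L_2(\GC)}\lesssim\|z^2\|\,\|z^2\|_V$. In particular $D[u](s)\to0$, so $u$ is a subsolution.

Put $x'=\sqrt s\,X$. As $s\to0$, uniformly for bounded $X$,
\[
y\to y_0(X)=(1-\kappa^2)Q(X)-v,\qquad b_s\to G(y_0),\qquad\text{where }G=B-yB'-vB' .
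\]
Therefore
\begin{align*}
\lim_{s\to0}s^{-2\beta}(E[u]-E_0)&=\frac{c_p}{2\beta}\int G(y_0)\big(G(y_0)-v\big)dX,\\
\lim_{s\to0}s^{-2\beta}D[u]&=c_p\int G(y_0)\big(y_0+B(y_0)+\kappa^2Q\big)dX .
\end{align*}
We estimate these limits with constants independent of small $\kappa$. The first integrand vanishes outside the shell $|y_0|\le\kappa$, whose volume is comparable to $\kappa$. On the shell it equals $-v^2|B'|(1-|B'|)+O(\kappa)$, and $|B'|(1-|B'|)$ has a positive lower bound where $|y_0|\le\kappa/2$. So the first limit is at most $-c\kappa+C\kappa^2$ with $c>0$.

In the second integral, $G(y_0)$ is bounded and has bounded support. On this support $y_0+B(y_0)$ is at most $\kappa$ and vanishes outside the shell. So the second limit is at most $C\kappa^2$. Fixing $\kappa$ small, and then $s_1$ small, gives $E[u]+KD[u]<E_0$ on $(0,s_1]$.
\end{proof}

\noindent{\it Proof of Theorem \ref{th2}(b).} Take the subsolution of Lemma \ref{l:imp}, with $s_1<T-t_*$. By continuity there are $s_-\in(0,s_1)$ and constants $E_1,\eta$ with $E_1+K\eta<E_0$, such that $E<E_1$ and $D<\eta$ on $[s_-,s_1]$. Lemma \ref{l:cont} gives a subsolution on $[t_*,T]$ with $E+KD<E_0$ for $t>t_*$. Theorem \ref{th:relax}, with $e\equiv E_0$, gives infinitely many weak solutions on $[t_*,T]$ with energy $E_0$. Preceding each by the free motion on $[0,t_*]$ completes the proof.\qed

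\section{Appendix}
\subsection{Boundary Layer for a Single Harmonic}
We record the standard expansion used in Lemma \ref{l:load}. Let $U\in\{U_1,U_2\}$. Let $Z(x',y)$ be the half-space profile $Z(y)$, rotated so that the $x_1$ and $r$ directions become $\nabla_\Gamma\varphi(x')$ and $-n(x')$. Let $\chi_0(r)$ be a cutoff to a thin collar, equal to $1$ near $r=0$.

\begin{lemma}\label{l:wkb}
Let $\al$ be smooth, with support in a fixed compact subset of $(t_1,T]\times\Gamma_1$, and let $0<h\le1$. The solution with zero data of $z''+Az=\ga^*(\al e^{i\theta/h})$ is $z_h+\zeta_h$, where
\begin{equation}\label{wkb}
z_h=h\,\chi_0(r)\,e^{i\theta/h}\Big(\al Z(x',r/h)+\sum_{j=1}^{j_0}h^jZ_j(t,x',r/h)\Big)
\end{equation}
and $\|\zeta_h\|_\bX+\sup|\ga\zeta_h|\le Ch^2\|\al\|_{C^l}$. Each $Z_j(t,x',y)$ is a linear combination of derivatives of $\al$, with coefficients which are smooth in $x'$ and of Schwartz class in $y\ge0$. These coefficients and the constants $j_0,l,C$ are independent of $\al$ and $h$.
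\end{lemma}
\begin{proof}
Let $\pd_t^2-{\rm div}\,\sigma$ and the traction operator act on fields $e^{i\theta/h}G(t,x',r/h)$. Expand their coefficients by Taylor's formula in $r=hy$. They become
\[
h^{-2}(\mathcal L_0+h\mathcal L_1+\cdots)\qquad\text{and}\qquad h^{-1}(\mathcal B_0+h\mathcal B_1),
\]
with coefficients polynomial in $y$. Since $|\nabla_\Gamma\varphi|=1$ and the material is isotropic, $(\mathcal L_0,\mathcal B_0)$ is the rotated half-space problem of Section 3.3.1.

At a real frequency $\eta$ dual to $y$, the symbol of $\mathcal L_0$ has the eigenvalues $c_p^2(1+\eta^2)-U^2$ and $c_s^2(1+\eta^2)-U^2$. Both are positive. So for any Schwartz right side, the equation for $\mathcal L_0$ has a Schwartz solution, by extension to $\R$ and Fourier transform. Since $\mathsf R(U)\ne0$, a unique decaying homogeneous solution adjusts its traction to any given value. Starting from $Z_0=\al Z$, we can therefore solve successively
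\[
\mathcal L_0Z_j=-\sum_{i=1}^j\mathcal L_iZ_{j-i},\qquad\mathcal B_0Z_j=-\mathcal B_1Z_{j-1}.
\]
For any given $l_0$, if $j_0$ and $l$ are large, the residual body and surface forces are $O(h^2\|\al\|_{C^l})$ in $C^{l_0}$. They vanish for $t\le t_1$.

The remainder $\zeta_h$ solves the linear problem with the opposite forces. The energy estimate bounds $\pd_t^i\zeta_h$ in $\bX$ for $i<l_0$. Near $\GC$ the boundary is smooth and carries traction conditions. Local elliptic regularity for the static traction problem then trades two time derivatives for two space derivatives at each step. For large $l_0$ it bounds $\zeta_h(t)$ in $H^d$ near $\GC$, uniformly in $t$. The Sobolev embedding completes the proof.
\end{proof}

\end{document}
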